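# Complete eigenbases for the elliptic Ruijsenaars and van Diejen systems, and the $E_8$ symmetry of the spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any number of particles and all nomes $0<p,q<1$, we prove that the commuting difference operators of the elliptic Ruijsenaars and van Diejen systems, together with their modular partners, have a complete orthonormal basis of joint eigenfunctions. The eigenfunctions are globally meromorphic, with an explicit denominator. We also prove that the energy spectrum of the $n$-particle van Diejen system is invariant, up to translation, under the Weyl group of $E_8$.

## 1. Introduction

The elliptic Ruijsenaars system (type A) [R1] and the van Diejen system (type BC) [vD, KH] each consist of $n$ commuting $q$-difference operators whose coefficients are built from theta functions of nome $p$. Interchanging $p$ and $q$ gives $n$ further operators. To obtain a quantum-mechanical model one needs a complete orthonormal basis of joint eigenfunctions. Constructing it is the aim of Ruijsenaars' programme [R2]. Van Diejen and Görbe [vDG] note that in type BC a self-adjoint realization is available only for one particle, and they study a truncation to a finite lattice instead.

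The best previous results that I know are these.

* Ruijsenaars [R3] constructed the joint eigenbasis in type BC for $n=1$, under restrictions on the couplings and on $\log p/\log q$. He proved $E_8$ invariance of the spectrum for couplings in a ball.
* Langmann, Noumi and Shiraishi [LNS] constructed orthogonal joint eigenfunctions in type A as power series in $p$, each convergent for small $|p|$ in an annular domain. They conjectured global meromorphy and anticipated a symmetry between $p$ and $q$. Rains and Rosengren [RR] showed that these formal series also diagonalize $Q$-operators.
* Komori [K2] studied essential self-adjointness of the Hamiltonians by perturbation theory.
* Rains [Ra1, Ra2] constructed a Fourier transform that gives the $E_8$ symmetry for all $n$ at the level of algebras of operators.

We solve the eigenbasis problem for all $n$ and all nomes in both types (Theorem A), and prove the spectral $E_8$ symmetry for all $n$ (Theorem B). These are existence results: we do not obtain closed formulas for the eigenfunctions.

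The proof has three steps. A quadratic form for the lowest Hamiltonian gives a complete basis of weak eigenfunctions, analytic along a path from $p=0$ to the given parameters. For small $p$, the higher Hamiltonians continue each of these to an entire function. Finally, by a lemma of Hartogs type, being entire propagates along the whole path, and the difference equations follow.

## 2. Statement of results

Fix $0<p,q<1$ and put
$$(z;p)=\prod_{i\ge0}(1-p^iz),\qquad (z;p,q)=\prod_{i,j\ge0}(1-p^iq^jz),$$
$$\theta(z)=\theta_p(z)=(z;p)(p/z;p),\qquad \Gamma(z)=\frac{(pq/z;p,q)}{(z;p,q)}.$$
Thus $\theta(pz)=\theta(1/z)=-\theta(z)/z$. We write $f(z^\pm)=f(z)f(1/z)$. For $x\in(\mathbb C^*)^n$ let $x^\nu=\prod x_j^{\nu_j}$, $q^\nu x=(q^{\nu_j}x_j)_j$ and $T^\nu f(x)=f(q^\nu x)$.

The root systems are:

* **Type A** ($n\ge2$): $\Phi=\Phi_s=\{e_i-e_j\}_{i\ne j}$.
* **Type BC** ($n\ge1$): $\Phi_s=\{\pm e_i\pm e_j\}_{i<j}$ and $\Phi=\Phi_s\cup\{\pm2e_j\}$.

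Let $W$ be the Weyl group, $\alpha^\vee=2\alpha/|\alpha|^2$, $\omega_k=e_1+\dots+e_k$, and let $\Lambda^+$ be the set of dominant vectors in $\mathbb Z^n$. In type A, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ are taken after orthogonal projection to $\sum v_j=0$. *Symmetric* means $W$-invariant, and *entire* means holomorphic on $(\mathbb C^*)^n$.

The couplings are $t$ and, in type BC, $\gamma\in\mathbb C^8$. Put
$$h_r=e^{\gamma_r},\qquad \eta=e^{\frac12\sum\gamma_r},\qquad u_r=(pq)^{1/2}h_r .$$
In type A all factors containing $u_r$ are omitted. Define
$$S_\nu=\prod_{\alpha\in\Phi_s}\prod_{0\le m<\langle\alpha,\nu\rangle}\theta(tq^mx^\alpha),\qquad Q_\nu=\prod_{\alpha\in\Phi}\prod_{0\le m<\langle\alpha,\nu\rangle}\theta(q^mx^\alpha),$$
$$U_\nu=\prod_{j,r}\prod_{0\le m<|\nu_j|}\theta\big(u_rq^mx_j^{\operatorname{sgn}\nu_j}\big),\qquad A_\nu=S_\nu/Q_\nu,\qquad B_\nu=A_\nu U_\nu .$$
For dominant $\mu,\nu$ we have $A_\mu\,T^\mu(A_\nu)=A_{\mu+\nu}$, and likewise for $B$.

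In type A, Ruijsenaars' commuting operators are $H_k=\sum_{\nu\in W\omega_k}B_\nu T^\nu$, and we put $H=H_1$.

In type BC, van Diejen's Hamiltonian is, up to normalization and an additive constant,
$$H=\sum_{\nu=\pm e_j}B_\nu T^\nu+b_0,\qquad b_0=\sum_{\varepsilon\in\{\pm1,\pm p^{1/2}\}}C_\varepsilon\,\frac{\prod_j\psi_\varepsilon(x_j)-q^n}{2\,\theta(t)\,\theta(t/q)}. \tag{1}$$
Here, for $\varepsilon^2=p^l$,
$$C_\varepsilon=(p\eta)^l\prod_r\theta(\varepsilon p^{1/2}h_r),\qquad \psi_\varepsilon(z)=t^l\,\frac{\theta(tq^{-1/2}\varepsilon z^\pm)}{\theta(q^{-1/2}\varepsilon z^\pm)}.$$
Since $\psi_\varepsilon\equiv q$ when $t=p$ or $t=q$, the singularities at these values of $t$ are removable. The commuting integrals $H_1,\dots,H_n$ of Komori and Hikami are recalled in §3; one has $H_1=H+\text{const}$.

In both types, $\widetilde H_k$ denotes $H_k$ with $p$ and $q$ interchanged. In type BC the formulas for these operators have poles at certain special parameters. At such a point, statements about the $H_k$ refer to any *regularization*: any family of operators, holomorphic in the parameters near that point, that is generically a polynomial in the $H_k$. The same convention applies to the $\widetilde H_k$.

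Call the couplings **admissible** if $pq<t<1$ and, in type BC,

* $pq<|u_r|<1$ for all $r$, and
* $\bar\gamma\in\sigma\gamma+2\pi i D_8$ for some $\sigma\in W(D_8)$ with $\sigma^2=1$.

Here $D_8$ is the lattice of integer vectors with even sum, and $W(D_8)$ acts by permutations and even sign changes. The second condition holds for all real and all purely imaginary $\gamma$.

With $N_a(z)=(az;p,q)(pqz/a;p,q)$, put
$$\Pi=\prod_{\alpha\in\Phi_s}(pqx^\alpha/t;p,q)\prod_{j,r}(pqx_j^\pm/u_r;p,q),$$
$$\frac1w=\prod_{\alpha\in\Phi}\Gamma(x^\alpha)\prod_{\alpha\in\Phi_s}N_t(x^\alpha)\prod_{j,r}N_{u_r}(x_j^\pm).$$
Both are symmetric in $p,q$, and $w\Pi^2$ is the usual elliptic Selberg weight. For admissible couplings $w\ge0$ on the unit torus $\mathbb T^n$. Let $\mathcal H=L^2(\mathbb T^n,w)^W$, let $\mathcal P$ be the space of symmetric Laurent polynomials, and write $\widehat X=\Pi X\Pi^{-1}$. Directly from the products, this conjugation replaces each factor of $S_\nu U_\nu$ as follows:
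$$\theta(az)\ \longmapsto\ \frac{N_a(z)}{N_a(qz)}=(az;p)(pqz/a;p),\qquad a\in\{t,u_r\}. \tag{2}$$

**Theorem A.** *For all $0<p,q<1$ and all admissible couplings, $\mathcal H$ has an orthonormal basis $\{G_\lambda\}_{\lambda\in\Lambda^+}$ with the following properties.*

1. *Each $G_\lambda$ is entire and symmetric, with real Laurent coefficients.*
2. *Each $G_\lambda/\Pi$ is a joint eigenfunction of $H_1,\dots,H_n,\widetilde H_1,\dots,\widetilde H_n$.*
3. *In type A, and in type BC with $p<q$, the operator $\widehat H$ is essentially self-adjoint on $\mathcal P$, and the $G_\lambda$ diagonalize its closure.*

In type A, and for real $\gamma$, the operators have real coefficients, so their eigenvalues are real. The $2n$ operators then become strongly commuting self-adjoint operators.

**Theorem B.** *In type BC let $p\le q$ and $\sigma\in W(E_8)$. If $(t,\gamma)$ and $(t,\sigma\gamma)$ are admissible, then the eigenvalues of $H(\gamma)$ and $H(\sigma\gamma)$ on the bases of Theorem A coincide, with multiplicities, up to a common additive constant.*

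This applies, for example, to all $\gamma\in i\mathbb R^8$, and to all real $\gamma$ of Euclidean length less than $\frac12\log(1/pq)$.

## 3. Algebras of difference operators

The use of residue and vanishing conditions in this section follows [GKV, Ra2]. Assume that $p,q,t$ are multiplicatively independent. We call the parameters *generic* if $p,q,t,h_1,\dots,h_8$ are multiplicatively independent.

A *wall* is an irreducible component of a hypersurface $x^\alpha=p^lq^j$, with $\alpha\in\Phi$ and $l,j\in\mathbb Z$. Let $\mathcal O$ be the ring of symmetric meromorphic functions with no poles on the walls $x^\alpha\in q^{\mathbb Z}$. Let $\Lambda=\mathbb Z^n$ in type A. In type BC let $\Lambda=\mathbb Z^n\cup(\kappa_0+\mathbb Z^n)$, where $\kappa_0=(\frac12,\dots,\frac12)$.

Fix an even integer $d$ (zero in type A) and a number $L$ with a chosen logarithm. For a finite sum $X=\sum_{\nu\in\Lambda}b_\nu T^\nu$ with meromorphic coefficients, and $\kappa\in\Lambda$, put
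$$X^\kappa=p^{d|\kappa|^2/2}x^{d\kappa}\sum_\nu L^{\langle\kappa,\nu\rangle}b_\nu(p^\kappa x)\,T^\nu .$$
Let $\mathcal D(d,L)$ be the space of $W$-invariant $X$ such that:

* **(D1)** $X^\kappa=X$ for $\kappa\in\mathbb Z^n$;
* **(D2)** each $b_\nu/S_\nu$ has poles only on walls;
* **(D3)** $X^\kappa\mathcal O\subset\mathcal O$ for all $\kappa\in\Lambda$.

By (D1), every $X^\kappa$ is $W$-invariant. A symmetric function cannot have a simple pole on $x^\alpha=1$. So (D3) is automatic when the coefficients have only simple poles, all lying on $x^\alpha\in p^{\mathbb Z}$.

The quotient $S_\mu T^\mu(S_\nu)/S_{\mu+\nu}$ is entire, and twisting by $\kappa$ respects products. Hence
$$\mathcal D(d,Lq^{-d'})\cdot\mathcal D(d',L)\subset\mathcal D(d+d',L). \tag{3}$$

**Lemma 1.** *Let $X\in\mathcal D(d,L)$, and let $Z$ be a wall in $\{q^mx^\alpha=p^l\}$. Put $j=j(\nu)=\langle\alpha,\nu\rangle-m$ and $\nu'=\nu-j\alpha^\vee$. Then $b_\nu$ has at most a simple pole on $Z$, and $L^{2lj/|\alpha|^2}b_\nu+b_{\nu'}$ has none. In particular, a pole of $b_\nu$ on $Z$ forces $j\ne0$ and $b_{\nu'}\ne0$.*

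*Proof.* Replacing $X$ by $X^\kappa$ with $\langle\alpha,\kappa\rangle=l$, we may assume $l=0$. Only $1$ and $s_\alpha$ fix all directions of $Z$. So for general $x\in Z$, the point $q^\mu x$ is $W$-conjugate to $q^\nu x$ only if $\mu\in\{\nu,\nu'\}$, and $q^\nu x$ has trivial stabilizer if $j\neq0$.

We can therefore choose $f\in\mathcal P$ such that the functions $f_\mu=T^\mu f$ have two properties. For $\mu\notin\{\nu,\nu'\}$ in the support, $f_\nu-f_\mu$ does not vanish identically on $Z$. If $j\ne0$, then $f_\nu-f_{\nu'}$ vanishes on $Z$ to exactly first order.

By (D3), $X(f^k)=\sum b_\mu f_\mu^k$ has no pole on $Z$ for any $k\ge0$. The same holds for $\sum b_\mu\varphi(f_\mu)$ whenever $\varphi$ is a polynomial with entire coefficients. Taking $\varphi(y)=\prod_{\mu\ne\nu}(y-f_\mu)$ shows that the pole of $b_\nu$ is at most simple, and absent if $j=0$. Taking $\varphi(y)=\prod_{\mu\ne\nu,\nu'}(y-f_\mu)$ shows that the residues of $b_\nu$ and $b_{\nu'}$ cancel. ∎

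On $y^\alpha=p^lq^j$ define
$$\partial_{\alpha,l,j}F(y)=F(y)-L^{2lj/|\alpha|^2}F(q^{-j\alpha^\vee}y).$$
If $F$ has no poles on walls, Lemma 1 gives
$$\operatorname{Res}_Z(XF)=\sum_{\nu:\,j(\nu)>0}(\operatorname{Res}_Zb_\nu)\cdot\partial_{\alpha,l,j(\nu)}F(q^\nu x). \tag{4}$$
For symmetric $F$ we have $\partial_{\alpha,0,j}F=0$.

**Lemma 2.** *In type BC, let $0\ne X\in\mathcal D(d,L)$, and let $\mu$ have maximal length in the support of $X$. Then $b_\mu/A_\mu$ is entire, and $d+8|\mu_i|\ge0$ for every $i$.*

*Proof.* Suppose $b_\mu$ has a pole on a wall in $\{q^mx^\alpha=p^l\}$. We may take $\langle\alpha,\mu\rangle=j+m\ge0$. Lemma 1 gives $j\ne0$ and
$$|\mu|^2\ge|\mu'|^2=|\mu|^2-|\alpha^\vee|^2jm .$$
Hence $0\le m<\langle\alpha,\mu\rangle$, and the pole is cancelled by $Q_\mu$. Together with (D2), this shows that $b_\mu/A_\mu$ is entire. By (D1) it is a theta function of $x_i$ with $d+8|\mu_i|$ zeros modulo $p^{\mathbb Z}$. ∎

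From now until §7, put $L=t^n$ in type A and $\log L=(2n-2)\log t+2\log(pq)+\sum\gamma_r$ in type BC. Then $B_\nu(p^\kappa x)=L^{-\langle\kappa,\nu\rangle}B_\nu(x)$ for $\kappa,\nu\in\mathbb Z^n$, and $L$ is symmetric in $p,q$. Let $\mathcal A$ be the set of $X\in\mathcal D(0,L)$, with shifts in $\mathbb Z^n$, for which each $b_\nu/(S_\nu U_\nu)$ has poles only on walls. This is an algebra, for the same reason as in (3). By (2), the coefficients of $\widehat X$ have poles only on walls when $X\in\mathcal A$.

### The Komori–Hikami operators

In type BC, for an affine root $a=(\alpha,m)$ put $x^a=q^mx^\alpha$. Let $\alpha_0=-2e_1$, $\alpha_i=e_i-e_{i+1}$ and $\alpha_n=2e_n$. The simple affine roots are $a_0=(\alpha_0,1)$ and $a_i=(\alpha_i,0)$ for $i\ge1$. Their reflections are $s_i$, with $s_0=T^{-e_1}s_{\alpha_0}$ acting by $x_1\mapsto q/x_1$. Put
$$c_0=\frac{\prod_{r>4}\theta(u_r/x_1)}{\theta(q/x_1^2)},\qquad c_i=\frac{\theta(tx^{\alpha_i})}{\theta(x^{\alpha_i})}\ \ (0<i<n),\qquad c_n=\frac{\prod_{r\le4}\theta(u_rx_n)}{\theta(x_n^2)},$$
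and define $c_a$ for all affine roots by covariance.

Say that $b$ has *exponent* $\xi\in\mathbb C^n$ if $b(p^\kappa x)=e^{\langle\kappa,\xi\rangle}b(x)$ for $\kappa\in\mathbb Z^n$. For a function with a specified exponent put $b^\sharp(x)=e^{-\langle\kappa_0,\xi\rangle}b(p^{\kappa_0}x)$. The function $c_i$ has exponent $-k_i\alpha_i$, where
$$2k_0=\log p+\sum_{r>4}\gamma_r,\qquad k_i=\log t\ \ (0<i<n),\qquad 2k_n=\log(pq^2)+\sum_{r\le4}\gamma_r .$$
Let $\rho_j=k_n+(n-j)\log t$, so that $\log L=2\rho_1+2k_0$.

For generic parameters and $\zeta\in W\rho$, there is a unique function $c_i'(\zeta)$ of $x^{\alpha_i}$ (of $x_1$ or $x_n$ when $i=0$ or $n$) with these properties:

* it has exponent $\langle\alpha_i^\vee,\zeta\rangle\alpha_i$;
* its poles are simple and lie on $x^{a_i}\in p^{\mathbb Z}$;
* $c_i-c_i'$ and $c_i^\sharp-c_i'^{\,\sharp}$ are regular on $x^{a_i}=1$.

Indeed, a function with multiplier outside $p^{\mathbb Z}$ is determined by its principal parts, which can be prescribed freely. It depends meromorphically on the parameters.

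For $\mu\in\Lambda^+$ choose a reduced word $T^\mu=s_{i_1}\cdots s_{i_N}$. Put $\zeta_0=\rho$, $\zeta_k=s_{\alpha_{i_k}}\zeta_{k-1}$, and
$$Y^\mu=\big(c_{i_1}s_{i_1}-c'_{i_1}(\zeta_0)\big)\cdots\big(c_{i_N}s_{i_N}-c'_{i_N}(\zeta_{N-1})\big). \tag{5}$$
Expand $Y^{\omega_k}$ into terms $bT^\nu\sigma$ with $\sigma\in W$, and drop $\sigma$. The result is $H_k$. We use the following published theorem.

**Theorem** (Komori–Hikami [KH]; see also [K1] and [Ch, Theorem 4.6], in additive notation). *The $H_k$ are $W$-invariant and commute.*

In both types put $H^\mu=\prod_kH_k^{\mu_k-\mu_{k+1}}$ for $\mu\in\Lambda^+$, with $\mu_{n+1}=0$.

**Proposition 3.** *We have $H\in\mathcal D(0,L)$. For generic parameters, $H^\mu\in\mathcal A$, its support lies in the convex hull of $W\mu$, its coefficient at $T^\mu$ is $B_\mu$, and $H_1-H$ is constant.*

*Proof.* Type A is immediate, so consider type BC. For $H$, only (D3) on $qx_j^{\pm2}=1$ needs checking. As $z=q^{1/2}x_1/\varepsilon\to1$, formula (1) gives
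$$B_{e_1}\sim\frac{\Xi}{1-z},\qquad b_0\sim-\frac{L^{l/2}\,\Xi}{1-z},\qquad \Xi=\frac{(-1)^l\prod_r\theta(\varepsilon p^{1/2}h_r)}{2(p;p)^2\,\theta(p^l/q)}\prod_{j>1}\frac{\psi_\varepsilon(x_j)}{t^l}.$$
Since $T^{e_1}f=f$ on $qx_1^2=1$ for symmetric $f$, this proves (D3) for $\kappa=0$ and $\kappa=\kappa_0$.

For $H^\mu$ it suffices to treat $\mu=\omega_k$.

*(D1).* Each term $bT^\nu\sigma$ of the $i$th factor in (5) has exponent
$$-\nu\log L+(\zeta_{i-1}-\rho)-\sigma(\zeta_i-\rho).$$
This rule is compatible with composition, and $\zeta_0=\zeta_N=\rho$. So every term of $Y^\mu$ has exponent $-\nu\log L$.

*(D3).* Each factor $c_i(s_i-1)+(c_i-c_i')$ preserves the absence of poles on the walls $x^\alpha\in q^{\mathbb Z}$. So does its $\sharp$-version. By the exponent rule, the product of the $\sharp$-versions yields $H_k^{\kappa_0}$.

*Vanishing.* For $g$ in the affine Weyl group let $I(g)=\{a>0:g^{-1}a<0\}$. Then $I(gg')\subset I(g)\cup gI(g')$. By induction, the coefficient of $g$ in (5), divided by the numerators of the $c_a$ with $a\in I(g)$, has poles only on walls. For dominant $\nu$, the set $I(T^\nu\sigma)$ contains all $(\alpha,m)$ with $0\le m<\langle\alpha,\nu\rangle$. Their numerators multiply to $S_\nu U_\nu$. The other $\nu$ follow by $W$-invariance.

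*Leading term.* Every $g$ that occurs satisfies $g\le T^\mu$ in the Bruhat order, which gives the support. Since $T^\mu$ is minimal in $T^\mu W$, the coefficient of $T^\mu$ is $\prod_{a\in I(T^\mu)}c_a=B_\mu$.

Finally, $H_1-H$ is a multiplication operator. It is entire by Lemma 2 and $p$-periodic by (D1), hence constant. ∎

## 4. An analytic family of eigenbases

In type BC we assume $p\le q$, as we may by symmetry. In type A all operators preserve the degree of homogeneity. We fix this degree and restrict $\mathcal H$, $\mathcal P$, $\Lambda^+$ and all functions accordingly.

Keep $q$ fixed, and join the given parameters to the trigonometric limit by the path
$$p(\tau)=\tau^2p,\qquad t(\tau)=t+(1-\tau)\epsilon_0,\qquad \gamma(\tau)=\gamma+(1-\tau)\beta,\qquad 0\le\tau\le1 .$$
Choose $\epsilon_0\ge0$ so that $t_0=t(0)<1$ is transcendental over $\mathbb Q(q)$. Choose $\beta$ small with $\bar\beta=\sigma\beta$, where $\sigma$ comes from the admissibility condition. The path is then admissible.

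For all but countably many $\tau$, the numbers $p(\tau),q,t(\tau)$ are multiplicatively independent. The solutions of $\bar\beta=\sigma\beta$ form a real form of $\mathbb C^8$, so we may take the $\beta_r$ linearly independent over $\mathbb Q$. With that choice the parameters are generic for all but countably many $\tau$. The present section does not need that choice, and it also allows $\beta=0$.

Put $v(x)=(\log|x_j|/\log q)_j$ and $\Omega_R=\{x:|v(x)|<R\}$. Thus $v(q^\nu x)=v(x)+\nu$. Let $\Delta$ be the Weyl denominator of $\Phi$, and let $V$ be the completion of $\mathcal P$ in the norm
$$\|f\|_V^2=\int_{\mathbb T^n}\big|(\Delta f)(q^{e_1/2}x)\big|^2 .$$
This norm and $\int|\Delta f|^2$ are both diagonal in the basis of Weyl characters. The ratio of their weights grows exponentially with the highest weight. Also, $w/|\Delta|^2$ is positive and continuous on $\mathbb T^n$, and holomorphic in $\tau$ near $[0,1]$. Hence $V\subset\mathcal H$ is a dense compact embedding. Elements of $V$ are holomorphic on a fixed neighbourhood of $\mathbb T^n$, and symmetric functions holomorphic on $\Omega_2$ belong to $V$. Write $\mathfrak m_\tau$ for the inner product of $\mathcal H$.

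**Lemma 4.** *There is a family of bounded forms $\mathfrak h_\tau$ on $V$, holomorphic near $[0,1]$ and Hermitian on $[0,1]$, such that $\mathfrak h_\tau+C\mathfrak m_\tau\ge c\|\cdot\|_V^2$ for some $c,C>0$. In type A, or if $p(\tau)<q$,*
$$\mathfrak m_\tau(\widehat Hf,g)=\mathfrak h_\tau(f,g) \tag{6}$$
*for all $g\in V$ and all symmetric $f$ holomorphic on $\Omega_2$.*

*Proof.* Let $\widehat B_\nu$ be $B_\nu$ after the substitution (2), and put $K(x)=(w\widehat B_{e_1})(q^{-e_1/2}x)$. Use $1/\Gamma(z^\pm)=\theta_p(z)\theta_q(qz)$. A pair $\pm\alpha\in\Phi_s$ with $\langle\alpha,e_1\rangle=1$, and in type BC the factors that depend only on $x_1$, contribute to $K$ respectively
$$\frac{\theta_q(q^{1/2}x^\alpha)}{N_t(q^{1/2}x^{\pm\alpha})}\qquad\text{and}\qquad \frac{(qx_1^{\pm2};q)}{(px_1^{\pm2};p)\prod_rN_{u_r}(q^{1/2}x_1^\pm)} .$$
These are strictly positive on $\mathbb T^n$. The remaining factors form the weight $w$ in $x_2,\dots,x_n$. Therefore $K(x)/|\Delta(q^{e_1/2}x)|^2$ is positive and continuous on $\mathbb T^n$, and holomorphic in $\tau$. Define
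$$\mathfrak h_\tau(f,g)=|We_1|\int_{\mathbb T^n}K(x)\,f(q^{e_1/2}x)\,\overline{g(q^{e_1/2}x)}+\int_{\mathbb T^n}wb_0\,f\bar g ,$$
with $b_0=0$ in type A. The first term is equivalent to the inner product of $V$. If $p(\tau)<q$, then $b_0$ is bounded on $\mathbb T^n$, so the second term is a compact form on $V$.

For $\varepsilon=\pm p^{1/2}$ we have $C_\varepsilon=p\prod_re^{-\gamma_r/2}\theta(\pm h_r)$. It follows that every $C_\varepsilon$ is invariant under $W(D_8)$ and under translation by $2\pi iD_8$. Admissibility then makes $b_0$ real on $\mathbb T^n$, so $\mathfrak h_\tau$ is Hermitian.

It remains to consider $\tau=1$ when $p=q$. There the poles $x_j^{\pm1}=\tau$ of $\psi_{p^{1/2}}$ approach the torus, and similarly for $\psi_{-p^{1/2}}$ with $x_j\mapsto-x_j$. Combined with the zeros of $w$, they occur through the factors
$$\frac{(1-x_j)(1-1/x_j)}{(1-\tau x_j)(1-\tau/x_j)}=\frac2{1+\tau}-\frac{1-\tau}{1+\tau}\sum_{k\ne0}\tau^{|k|-1}x_j^k .$$
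The rest of the integrand has exponentially decaying Fourier coefficients. So the second term continues holomorphically across $\tau=1$ as a compact form.

A compact form is bounded by $\epsilon\|\cdot\|_V^2+C_\epsilon\mathfrak m_\tau$ for any $\epsilon>0$, because $\mathfrak m_\tau$ is positive definite. This gives the lower bound, uniformly on $[0,1]$.

For (6), it suffices by density to take $g\in\mathcal P$. By symmetry the shift terms of $\widehat H$ contribute
$$|We_1|\int w\widehat B_{e_1}\,f(q^{e_1}x)\,\overline{g(1/\bar x)} .$$
Substitute $x\mapsto q^{-e_1/2}x$, and move the contour from $|x_1|=q^{1/2}$ to $|x_1|=1$. By the displayed factors of $K$, no poles are crossed. ∎

At $\tau=0$ the operator $\widehat H$ becomes a Macdonald or Koornwinder operator $H^{(0)}$, independent of $\gamma$. Expanding its coefficients for $|x_1|\gg\dots\gg|x_n|\gg1$ shows that it is triangular on $\mathcal P$ in the dominance order. Its diagonal entries are
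$$\sum_it_0^{\,n-i}q^{\lambda_i}\quad\text{(type A)},\qquad \text{const}+\sum_it_0^{\,i-1}q^{-\lambda_i}\quad\text{(type BC)}.$$
These are distinct by the choice of $t_0$. The eigenpolynomials $P_\lambda$ form a basis of $\mathcal P$, which is orthogonal by (6).

Call $G\in V$ a *weak eigenfunction* with eigenvalue $E$ if $\mathfrak h_\tau(G,\cdot)=E\,\mathfrak m_\tau(G,\cdot)$.

**Proposition 5.** *For each $\lambda\in\Lambda^+$ there are holomorphic functions $E_\lambda(\tau)\in\mathbb C$ and $G_\lambda(\tau)\in V$ on a neighbourhood of $[0,1]$, with $G_\lambda(0)=P_\lambda$, such that the following holds. For every $\tau\in[0,1]$ the $G_\lambda(\tau)$ form an orthogonal basis of $\mathcal H$, and are weak eigenfunctions with eigenvalues $E_\lambda(\tau)$. All multiplicities are finite, and each $E_\lambda(\tau)$ is simple for sufficiently small $\tau$.*

*Proof.* Let $\mathbf B$ and $\mathbf M$ be the operators on $V$ representing $\mathfrak h_\tau+C\mathfrak m_\tau$ and $\mathfrak m_\tau$. The weak equation is $\mathbf MG=\chi\mathbf BG$, with $\chi=1/(E+C)$. The operators $\mathbf B^{-1/2}\mathbf M\mathbf B^{-1/2}$ form an analytic family of compact, positive, injective operators. By Rellich's theorem [Ka, II.6 and VII.3], near any $\tau$ each eigenvalue splits into finitely many analytic branches with orthogonal analytic eigenvectors.

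Along a branch,
$$\chi'\,(\mathbf BG,G)=(\mathbf M'G,G)-\chi\,(\mathbf B'G,G).$$
Since $\partial_\tau\log w$ is bounded on $\mathbb T^n$, we have $\pm\mathbf M'\le\text{const}\cdot\mathbf M$. Hence $|\chi'|\le\text{const}\cdot\chi$, and no branch can tend to $0$. Thus every branch continues over all of $[0,1]$. At $\tau=0$ the eigenvalues are simple, with eigenvectors $P_\lambda$. So the branches are labelled by $\Lambda^+$, and they exhaust the eigenvectors at every $\tau$. Their span is dense in $V$, hence in $\mathcal H$. ∎

**Lemma 6.** *Fix $\lambda$ and $R\ge2$. For small $\tau$, the function $G_\lambda(\tau)$ is holomorphic on $\Omega_R$ and satisfies $\widehat HG_\lambda=E_\lambda G_\lambda$. It tends to $P_\lambda$ locally uniformly on $\Omega_R$ as $\tau\to0$. If $\beta=0$, the Taylor coefficients of $E_\lambda$ at $0$ are Laurent polynomials in the $e^{\gamma_r/2}$.*

*Proof.* Expand $\widehat H=\sum\tau^mH^{(m)}$. Measure the degree of a Laurent polynomial by the $\ell^1$-norm of its exponents. The product formulas show that the coefficients of $H^{(m)}$ are Laurent polynomials of degree $O(m+1)$, divided by the fixed polynomial $\prod_\alpha(1-x^\alpha)\prod_j(1-qx_j^{\pm2})$. For $f\in\mathcal P$, the function $\widehat Hf$ has no poles on the zeros of this polynomial. So $H^{(m)}$ preserves $\mathcal P$ and raises the degree by $O(m)$.

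Since $H^{(0)}$ has simple spectrum, the perturbation recursion gives a formal eigenvalue and a formal eigenfunction $P_\lambda+\sum_{m\ge1}\tau^mG^{(m)}$. Here $G^{(m)}\in\mathcal P$ has degree $O(m)$ and is $\mathfrak m_0$-orthogonal to $P_\lambda$. If $\beta=0$, all coefficients are Laurent polynomials in the $e^{\gamma_r/2}$.

By (6), this pair solves the weak equation formally. A formal weak solution with this normalization is unique, as one sees by testing against each $P_\mu$ order by order. So the pair is the Taylor series of $(E_\lambda,G_\lambda)$, after $G_\lambda$ is rescaled by a function holomorphic and nonzero near $0$.

Cauchy's estimate now gives $\|G^{(m)}\|_V\le C^{m+1}$. With the degree bound, $G^{(m)}$ grows at most exponentially in $m$ on $\Omega_R$. So the series converges there for small $\tau$. ∎

## 5. Small nome

In §§5–6 the $\beta_r$ are linearly independent over $\mathbb Q$.

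**Proposition 7.** *Fix $\lambda$. For all sufficiently small generic $\tau>0$, the function $G=G_\lambda(\tau)$ is entire, and $F=G/\Pi$ is an eigenfunction of every $H_k$ and every $\widetilde H_k$.*

*Proof.* By (6) and the simplicity of $E_\lambda$, we have:

> $(*)$ A symmetric solution of $\widehat HG'=E_\lambda G'$ that is holomorphic on $\Omega_2$ is a multiple of $G$.

**Step 1: the operators $H_k$.** Fix a large $R_0$, depending only on $n$. For small $\tau$, the function $G$ is holomorphic and $\Pi$ has no zeros on $\Omega_{R_0}$. By Lemma 1, the coefficients of $H_k$ have poles only on walls $q^mx^\alpha=p^l$ with $m$ bounded. For small $\tau$, those with $l\ne0$ miss $\Omega_{R_0}$. On those with $l=0$, the residue (4) vanishes. So $H_kF$ is holomorphic on $\Omega_2$. Since $H_k$ commutes with $H$, $(*)$ shows that $F$ is an eigenfunction of $H_k$.

**Step 2: $G$ is entire.** Suppose that $G$ is holomorphic on $\Omega_R$, with $R_0\le R<\infty$. It suffices to extend it to some $\Omega_{R+\epsilon}$. Write the eigenvalue equation for $\widehat H^\mu$ as
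$$\widehat B_\mu(x)\,G(q^\mu x)=e_\mu G(x)-\sum_{\nu\ne\mu}\widehat b_\nu(x)\,G(q^\nu x). \tag{7}$$
The $\widehat b_\nu$ have at most simple poles, all on walls. By (2) and admissibility, the numerator of $\widehat B_\mu$ has no zeros where $v(x)$ is dominant.

*Meromorphic extension.* Let $v$ be dominant with $|v|=R$. Since $R$ is large, $\langle\alpha_k,v\rangle>2$ for some simple root $\alpha_k$. Then $y=v-\omega_k$ is dominant and $\langle\alpha_k,y\rangle>0$.

Let $\nu\ne\omega_k$ lie in the convex hull of $W\omega_k$. Then $\omega_k-\nu$ is a nonnegative combination of simple roots. It involves $\alpha_k$, because $\langle\omega_k,\omega_k-\nu\rangle>0$. Hence $|y+\nu|<|y+\omega_k|=R$. Also $|y|<R$. So (7), with $\mu=\omega_k$ and $v(x)$ near $y$, continues $G$ meromorphically over a small ball around $v$.

These continuations and their $W$-images agree on overlaps, by the identity theorem. Thus $G$ is meromorphic on some $\Omega_{R+\epsilon}$, with poles on finitely many walls.

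*Absence of poles.* A wall has connected intersection with $\Omega_{R+\epsilon}$, so a polar wall $Z$ must miss $\Omega_R$. After shrinking $\epsilon$, we may assume that $v(Z)$ is tangent to the sphere of radius $R$. By symmetry, we may assume that the point of tangency is $v=R\alpha/|\alpha|$ for a dominant root $\alpha$. For $\mu=\alpha^\vee$ or $2\alpha^\vee$, and $v(x)$ near $v-\mu$, all values of $G$ on the right of (7) are taken inside $\Omega_R$.

First take $\mu=\alpha^\vee$. The left side of (7) has a pole on $q^{-\mu}Z$, so some $b_\nu$ has a pole there. Write $q^{-\mu}Z\subset\{q^mx^\alpha=p^l\}$. By Lemma 1, $m$ is the mean of two distinct integers $\langle\alpha,\nu\rangle$ and $\langle\alpha,\nu'\rangle$ in $[-2,2]$. So $|m|\le1$.

Now take $\mu=2\alpha^\vee$. Then $q^{-\mu}Z\subset\{q^{m+2}x^\alpha=p^l\}$, and $Q_\mu$ vanishes there because $0\le m+2<4$. So the left side of (7) has at least a double pole, while the right side has at most a simple pole. This contradiction proves that $G$ is entire.

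**Step 3: the modular partners.** By genericity $F$ has no poles on walls. We claim that
$$\partial_{\alpha,l,j}F=0\qquad\text{for all }\alpha\in\Phi\text{ and }l,j\in\mathbb Z. \tag{8}$$
We may assume that $\alpha$ is dominant. The case $j=0$ is trivial, and the cases $\pm j$ are equivalent. We use induction on $j\ge1$.

Apply (4) to $H^\mu$ with $\mu=j\alpha^\vee$, on any wall in $\{q^jx^\alpha=p^l\}$. The left side vanishes, since $H^\mu F=e_\mu F$. On the right, $j(\mu)=j$, and $j(\nu)<j$ for every other $\nu$ in the support. Since $B_\mu$ has nonzero residue on this wall, (8) follows.

On $y^\alpha=p^lq^j$ we have $s_\alpha(q^{-j\alpha^\vee}y)=p^{-l\alpha^\vee}y$. So (8) can be rewritten as
$$F(y)=L^{2lj/|\alpha|^2}F(p^{-l\alpha^\vee}y),$$
which is (8) with $p$ and $q$ interchanged. Formula (4) for $\widetilde H_k$ now shows that $\widetilde H_kF$ has no poles on walls. The coefficients of $\Pi\widetilde H_k\Pi^{-1}$ have no other poles, so $\Pi\widetilde H_kF$ is entire.

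By (D1), the coefficients of $H$ have multipliers $L^{-\langle\kappa,\nu\rangle}$ under $p$-shifts, and those of $\widetilde H_k$ have the same multipliers under $q$-shifts. So the two operators commute term by term. By $(*)$, $\widetilde H_kF$ is a multiple of $F$. ∎

## 6. Proof of Theorem A

The following is a variant of Hartogs' classical lemma.

**Lemma 8.** *Let $O\subset\mathbb C$ be a domain containing a real interval $I$. Let $a_\nu$, $\nu\in\mathbb Z^n$, be holomorphic on $O$, with $\sup_\nu|a_\nu|$ locally bounded. If $\sum a_\nu(\tau)x^\nu$ is entire for almost every $\tau\in I$, then the series converges locally uniformly on $O\times(\mathbb C^*)^n$.*

*Proof.* Passing to relatively compact subdomains and rescaling, assume $|a_\nu|\le1$. For $\nu\ne0$, the functions $\phi_\nu=\|\nu\|_1^{-1}\log|a_\nu|$ are nonpositive, and are subharmonic or identically $-\infty$. They tend to $-\infty$ almost everywhere on $I$.

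On a half-disc with diameter in $I$, each $\phi_\nu$ is bounded above by its integral over the diameter against harmonic measure. By Fatou's lemma, $\phi_\nu\to-\infty$ throughout the half-disc. Hence no subsequence converges in $L^1_{\rm loc}(O)$.

By the compactness theorem for subharmonic functions [Hö, Theorem 4.1.9], a sequence that is bounded above on a domain and has no such subsequence tends to $-\infty$ locally uniformly. This is the assertion. ∎

*Proof of Theorem A.* The Fourier coefficients of $\Delta G_\lambda(\tau)$ are holomorphic on a connected neighbourhood $O$ of $[0,1]$, and are bounded by a constant times $\|G_\lambda(\tau)\|_V$. By Proposition 7 and Lemma 8, $\Delta G_\lambda$ is holomorphic on $O\times(\mathbb C^*)^n$. It is antisymmetric, so $G_\lambda$ is holomorphic there too.

Let $X$ be one of the $H_k$ or $\widetilde H_k$. The function
$$(\widehat XG_\lambda)(x)\,G_\lambda(y)-(\widehat XG_\lambda)(y)\,G_\lambda(x)$$
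is meromorphic in $(\tau,x,y)$ for $\tau$ near $(0,1]$. It vanishes for small generic $\tau$, so it vanishes identically. Letting $\tau\to1$ through generic values proves (2), also for regularizations. In the same way $\widehat HG_\lambda=E_\lambda G_\lambda$ along the whole path.

Orthogonality and completeness at $\tau=1$ come from Proposition 5. The involution $f(x)\mapsto\overline{f(\bar x)}$ conjugates both forms. So it preserves the line $\mathbb CG_\lambda(\tau)$ for small $\tau$, and by analyticity for all $\tau$. We can thus normalize $G_\lambda(1)$ to be a unit vector with real Laurent coefficients. This proves (1).

In the cases listed in (3), $\widehat H$ is symmetric on $\mathcal P$ by (6). Symmetric truncations of the Laurent series of $G_\lambda$ converge locally uniformly, hence in the graph norm. So the closure of $\widehat H$ has an orthonormal basis of eigenvectors, and is self-adjoint. ∎

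**Corollary.** *The meromorphy conjecture of [LNS] holds for real $0<q,t<1$: their convergent eigenfunctions become entire after multiplication by $\Pi$.*

*Proof.* For small $p>0$, such a product is a symmetric eigenfunction of $\widehat H$, holomorphic on $\Omega_2$. By (6) it is a weak eigenfunction. So it is a finite linear combination of the $G_\mu$, and is entire. Lemma 8 extends this to the whole disc of convergence in $p$. ∎

## 7. Proof of Theorem B

Take $\beta=0$. We show that the Taylor series of $E_\lambda(\tau;\gamma)-E_0(\tau;\gamma)$ at $\tau=0$ is invariant under $W(E_8)$. Proposition 5 then gives the theorem at $\tau=1$, since the form $\mathfrak h_1$ does not depend on the path.

The operator $\widehat H$ is invariant under $W(D_8)$, by (2) and the invariance of the $C_\varepsilon$. The group $W(E_8)$ is generated by $W(D_8)$ and the reflection
$$\gamma\mapsto\gamma'=\gamma-\tfrac14\Big(\sum_r\gamma_r\Big)(1,\dots,1).$$
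We first treat this reflection on the real hyperplanes $\sum\gamma_r=-2k\log q$, for $k=1,2,\dots$. There $u_r'=q^{k/2}u_r$. The intertwining operators below are special cases of Rains' Fourier transform [Ra1, Ra2]; we derive the properties that we need. Assume that $p,q,t$ are multiplicatively independent.

**Step 1: the intertwiners.** Put $L_k=(t^{n-1}pq^{1-k})^2$, $M_b=\prod_j\theta(bx_j^\pm)$, and
$$J_k(b)=\sum_{\nu\in\{\pm1/2\}^n}A_\nu\prod_j\theta\big(q^{k/2}b\,x_j^{2\nu_j}\big)\,\theta\big(pq^{k/2}x_j^{2\nu_j}/b\big)\;T^\nu .$$
Quasi-periodicity of $\theta$ gives $J_k(b)\in\mathcal D(-2,L_{1-k})$, and $M_b\in\mathcal D(2,L)$ for every $L$. We claim that
$$J_k(b)J_{k-1}(b')=J_k(b')J_{k-1}(b). \tag{9}$$
By (3), the difference of the two sides lies in $\mathcal D(-4,L_{2-k})$. Its coefficient at $(1,\dots,1)$ vanishes by inspection. So every vector in its support has a zero coordinate, and Lemma 2 forces the difference to vanish.

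Define $D_0=1$ and $D_k=J_k(b)D_{k-1}M_b^{-1}$. Then $D_1=\sum_{\nu\in\{\pm1/2\}^n} A_\nu T^\nu$. By induction $D_k$ is independent of $b$, since
$$J_k(b)D_{k-1}M_{b'}=J_k(b)J_{k-1}(b')D_{k-2}$$
is symmetric in $b,b'$ by (9). In particular, the poles introduced by $M_b^{-1}$ cancel. Taking $b$ general, we get $D_k\in\mathcal D(-4k,L_k)$. Its support lies in $[-k/2,k/2]^n$, and its coefficient at $k\kappa_0$ is $A_{k\kappa_0}$.

**Step 2: the intertwining relation.** On the $k$th hyperplane, $H(\gamma)\in\mathcal D(0,L_k)$ and $H(\gamma')\in\mathcal D(0,L_kq^{4k})$. So
$$X=D_kH(\gamma)-H(\gamma')D_k\in\mathcal D(-4k,L_k).$$
By Lemma 2, a dominant vector of maximal length in the support of $X$ has all coordinates at least $k/2$. It is therefore $k\kappa_0+e_1$ or $k\kappa_0$.

At $k\kappa_0+e_1$, both products have the coefficient $A_{k\kappa_0+e_1}\prod_r\theta(q^{k/2}u_rx_1)$, so this term cancels. The coefficient of $X$ at $k\kappa_0$, divided by $A_{k\kappa_0}$, is entire and $p$-periodic, hence a constant $C$. Lemma 2 applied to $X-CD_k$ now gives
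$$D_kH(\gamma)=\big(H(\gamma')+C\big)D_k. \tag{10}$$

**Step 3: matching the eigenvalues.** Fix $\lambda$ and a real $\gamma$ on the $k$th hyperplane. For small $\tau$ both $\gamma$ and $\gamma'$ are admissible, and §4 applies on a short interval of $\tau$. Put
$$G'=\Pi(\gamma')\,D_k\,\Pi(\gamma)^{-1}G_\lambda(\tau;\gamma).$$
As in Step 1 of Proposition 7, $G'$ is holomorphic on $\Omega_2$ for small $\tau$. By (10) and (6), it satisfies the weak equation for $\gamma'$ with eigenvalue $E_\lambda(\tau;\gamma)-C$.

Taking $b=p^{1/2}$ in the recursion shows that $D_k\to D^k$ as $\tau\to0$, where $D=D_1|_{\tau=0}$. Hence $G'\to D^kP_\lambda$, first away from the walls and then on $\mathbb T^n$ by the maximum principle. Expansion for $|x_1|\gg\dots\gg|x_n|\gg1$ shows that $D$ is triangular on $\mathcal P$, with nonzero diagonal entries $q^{-\frac12\sum\lambda_j}$. So for small $\tau$, $G'$ is not orthogonal to $G_\lambda(\tau;\gamma')$, and therefore
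$$E_\lambda(\tau;\gamma')=E_\lambda(\tau;\gamma)-C .$$
The constant $C$ does not depend on $\lambda$. Thus $E_\lambda-E_0$ has the same Taylor series at $\gamma$ and at $\gamma'$.

**Step 4: all couplings.** Consider a Taylor coefficient of
$$(E_\lambda-E_0)(\tau;\gamma)-(E_\lambda-E_0)(\tau;\gamma').$$
By Lemma 6, it is a finite linear combination of exponentials of real linear forms in $\gamma$. By Step 3, it has infinitely many zeros on every real line parallel to $(1,\dots,1)$. A nonzero exponential sum with real exponents has only finitely many real zeros. So the coefficient vanishes on $\mathbb R^8$, and hence on $\mathbb C^8$. This proves Theorem B. ∎

## References

[Ch] O. Chalykh, *Dunkl and Cherednik operators*, arXiv:2409.09005.

[GKV] V. Ginzburg, M. Kapranov, E. Vasserot, *Residue construction of Hecke algebras*, Adv. Math. 128 (1997).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

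[Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer.

[K1] Y. Komori, *Theta functions associated with the affine root systems and the elliptic Ruijsenaars operators*, arXiv:math/9910003.

[K2] Y. Komori, *Essential self-adjointness of the elliptic Ruijsenaars models*, J. Math. Phys. 42 (2001).

[KH] Y. Komori, K. Hikami, *Quantum integrability of the generalized elliptic Ruijsenaars models*, J. Phys. A 30 (1997); *Affine R-matrix and the generalized elliptic Ruijsenaars models*, Lett. Math. Phys. 43 (1998).

[LNS] E. Langmann, M. Noumi, J. Shiraishi, *Construction of eigenfunctions for the elliptic Ruijsenaars difference operators*, arXiv:2012.05664.

[Ra1] E. M. Rains, *Multivariate quadratic transformations and the interpolation kernel*, SIGMA 14 (2018), 019.

[Ra2] E. M. Rains, *Elliptic double affine Hecke algebras*, SIGMA 16 (2020), 111.

[RR] E. M. Rains, H. Rosengren, *Q-operators for the Ruijsenaars model*, arXiv:2503.18057.

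[R1] S. N. M. Ruijsenaars, *Complete integrability of relativistic Calogero–Moser systems and elliptic function identities*, Comm. Math. Phys. 110 (1987).

[R2] S. N. M. Ruijsenaars, *Hilbert–Schmidt operators vs. integrable systems of elliptic Calogero–Moser type I, II*, Comm. Math. Phys. 286 (2009).

[R3] S. N. M. Ruijsenaars, *Hilbert–Schmidt operators vs. integrable systems of elliptic Calogero–Moser type IV. The relativistic Heun (van Diejen) case*, SIGMA 11 (2015), 004.

[vD] J. F. van Diejen, *Integrability of difference Calogero–Moser systems*, J. Math. Phys. 35 (1994), 2983–3004.

[vDG] J. F. van Diejen, T. Görbe, *Eigenfunctions of a discrete elliptic integrable particle model with hyperoctahedral symmetry*, arXiv:2108.00499.
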